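\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\def\RR{{\mathbb R}}\def\CC{{\mathbb C}}\def\ZZ{{\mathbb Z}}
\def\Op{\mathop{\rm Op}\nolimits}\def\Lip{\mathop{\rm Lip}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}\def\one{{\bf 1}}\def\D{{\cal D}}
\def\qed{\hfill{\bf q.e.d.}\medskip}
\def\lab#1{\medskip\noindent{\bf #1}\ }
\begin{document}

\begin{center}
{\Large Torelli groups of punctured surfaces\\[2mm] have the Haagerup property}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the Torelli group of a surface of any genus with at least one
puncture or boundary component acts properly by affine isometries on a Hilbert
space. The proof uses the quantum Teichm\"uller representations with the
quantization parameter on the unit circle.
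\end{abstract}

\section{Introduction}

Our aim is to construct proper affine isometric actions of Torelli groups on
Hilbert spaces. A countable group with such an action is said to have the
Haagerup property. By \cite{CCJJV}, it is enough to find positive definite
functions on the group which (1) tend to zero at infinity and (2) are
arbitrarily close to $1$ on any given finite set.

Torelli groups are known to have infinite abelian quotients \cite{Jo} and to
embed coarsely in a Hilbert space \cite{Ha,Ki}. The Torelli group of the closed
surface of genus two is free \cite{Me}. In higher genus these results give no
proper action. The question is recorded in \cite[Sec.~9.1]{GJV} and \cite{Qu}
already for the Artin braid groups, which correspond to genus zero.

We treat arbitrary positive genus. We show that a subgroup of the mapping class
group of a punctured surface has the Haagerup property whenever its image in
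$Sp(2g,\ZZ)$ is amenable. This covers the Torelli groups and the braid groups of
closed surfaces of genus at least two. In genus one we obtain the property for
the whole mapping class group, with any number of punctures. Torelli groups of
closed surfaces are not covered.

The plan is as follows. In Sec.~2 we describe the two ways in which a sequence
of mapping classes can tend to infinity. In Sec.~3 we recall the graph
coordinates and express cutting along curves in terms of them. In Sec.~4 we
quantize, state the results, and prove them.

The main tool is the quantum flip of Chekhov and Fock \cite{CF}, found
independently by Kashaev \cite{K1}, together with its symmetry
$\hbar\mapsto1/\hbar$. Because of this symmetry the representation depends only
on $Q=\hbar^{1/2}+\hbar^{-1/2}$. It is unitary for all $Q>0$, including the
interval $0<Q<2$ where $|\hbar|=1$ \cite{FKV}. There are two classical limits.
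As $Q\to\infty$ we see the proper action on the Teichm\"uller space, and
analyticity in $Q$ lets us deduce (1) on every interval. As $Q\to0$ we see the
action on complex local systems, where the Torelli group has a fixed point with
unipotent derivatives. This gives (2).

An analytic family of mapping class group representations joining two geometric
ones was constructed by Costantino and Martelli \cite{CM} from skein theory. The
relation between the quantum dilogarithm and complex local systems is familiar
in Chern--Simons theory \cite{Di}. Cutting in quantum Teichm\"uller theory was
developed in \cite{Te,SS}; we prove the version we need. The use of analytic
continuation to exclude bound states goes back to Thomas \cite{Th}.

\section{Mapping class group. Curve description.}

A {\em curve} is an isotopy class of essential nonperipheral simple closed
curves. Let $S$ be a connected oriented surface of finite type with at least one
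puncture and at least one curve. Let $\D(S)$ be the group of mapping classes
fixing each puncture. We write $T_\gamma$ for a Dehn twist, $i(\cdot,\cdot)$ for
the intersection number, and $|\delta|_\tau$ for the number of intersections of
$\delta$ with an ideal triangulation $\tau$. Fix a marking $\Delta$, which is a
finite set of curves filling $S$. The letter $C$ denotes various constants.

We use the following facts about the subsurface projections $\pi_Z$, their
distances $d_Z$, and triangulations.

\lab{M.1} \cite{MM} We have $\max_Zd_Z(\Delta,g\Delta)\to\infty$ as
$g\to\infty$. Two pants decompositions with bounded $d_Z$ for all nonannular $Z$
are at a bounded distance in the pants graph.

\lab{M.2} \cite{BKMM} A marking projects to a marking of any subsurface $X$, and
this changes its projections to all $Z\subset X$ by a bounded amount. The same
holds for a curve $\delta$ and a curve of $\pi_X(\delta)$ that meets $Z$.

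\lab{M.3} \cite{CR} Two curves with bounded $d_Z$ for all $Z$ met by both have a
bounded intersection number.

\lab{M.4} \cite{Ra} Consider the Teichm\"uller geodesic with foliations
$\alpha,\alpha'$. If a curve crossed by both is sufficiently short somewhere on
it, then $d_Z(\alpha,\alpha')$ is large for some $Z$, possibly an annulus,
disjoint from this curve.

\lab{M.5} \cite{Bell} There is $C_0$ such that, if $|\delta|_\tau>C_0$, then
$|\delta|_{\tau'}\le(1-1/C_0)|\delta|_\tau$ for some $\tau'$ which is either a
flip of $\tau$ or $T_\gamma^k\tau$ with $|\gamma|_\tau\le C_0$.
\medskip

Let $\Gamma$ be a multicurve and $\delta$ a curve with $N=i(\delta,\Gamma)>0$.
The arcs of $\delta\setminus\Gamma$ form boundedly many parallel classes. Call an
arc {\em wide} if its class has at least $c_0N$ members, where $c_0>0$ is small
and depends only on $S$. A curve is {\em derived} from $(\delta,\Gamma)$ if it is
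homotopic to a concatenation of at most twelve wide arcs and subarcs of $\Gamma$.

\begin{lemma}\label{surg}
{\bf 1.} A derived curve $\beta$ satisfies, for all measured laminations $x$,
\begin{equation}\label{der}
i(x,\beta)\le C\bigl(i(x,\delta)/N+i(x,\Gamma)\bigr).
\end{equation}
{\bf 2.} There is a triangulation with $|\delta|_\tau\le CN$,
$|\Gamma|_\tau\le C$, and $|\beta|_\tau\le C$ for all derived $\beta$.

\noindent{\bf 3.} Let $\gamma$ be a component of $\Gamma$ with the largest
$i(\delta,\gamma)$. Some derived curve crosses $\gamma$ once or twice and misses
the other components. If $\Gamma=\partial Y$, where $Y$ is neither an annulus nor
a pair of pants, then some curve of $\pi_Y(\delta)$ is derived.
\end{lemma}

\noindent{\bf Proof.} Use geodesic representatives. A wide class contains an arc
of $x$-measure at most $i(x,\delta)/(c_0N)$, and replacing an arc by a parallel
one costs two subarcs of $\Gamma$. This proves (\ref{der}).

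Up to homeomorphism there are finitely many systems of disjoint nonparallel arcs
in $S\setminus\Gamma$. Twists about $\Gamma$ reduce the twisting of $\delta$
around each component to at most one turn. This gives $\tau$. The bound for
$\beta$ is (\ref{der}) applied to a filling set of curves of bounded
$\tau$-length.

On each side of $\gamma$ choose a wide arc ending there. If one of them joins the
two sides of $\gamma$, or if both end on the same side of another component, we
can close up to a curve crossing $\gamma$ once. Otherwise each gives an essential
arc returning to its own side of $\gamma$: if it ends on another component, go
around that component and back. Join these two disjoint arcs along $\gamma$. The
last assertion is the usual surgery of a wide arc in $Y$.\qed

\begin{prop}\label{dich}
Let $g_n\to\infty$ in $\D(S)$. After passing to a subsequence, there are
$\delta_n\in\Delta$ and $\delta_n'\in g_n\Delta$ for which one of the following
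holds.

\lab{A.} There are curves $\gamma_n$, and curves $\beta_n,\beta_n'$ crossing
$\gamma_n$ and derived from $(\delta_n,\gamma_n)$, $(\delta_n',\gamma_n)$, such
that a mapping class takes $(\gamma_n,\beta_n,\beta_n')$ to
$(\gamma,\beta,T_\gamma^{k_n}h_n\beta')$. Here $\gamma,\beta,\beta'$ are fixed,
$|k_n|\to\infty$, and $h_n$ is a product of a fixed number of factors. Each
factor is either a fixed mapping class preserving $\gamma$ or an arbitrary power
of the twist about a fixed curve disjoint and distinct from $\gamma$.

\lab{B.} There are subsurfaces $Y_n$ filled by curves $\alpha_n,\alpha_n'$ whose
Teichm\"uller geodesic contains a uniformly thick segment of length tending to
infinity. The curve $\alpha_n$ equals $\delta_n$ or is derived from
$(\delta_n,\partial Y_n)$, and likewise for $\alpha_n'$ and $\delta_n'$.
\end{prop}

\noindent{\bf Proof.} Put $d_Z=d_Z(\Delta,g_n\Delta)$. If these numbers are
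unbounded for nonannular $Z$, choose $Y_n$ of the least complexity with
$d_{Y_n}\to\infty$. Call a curve of $Y_n$ {\em central} if its distances from the
projections of $\Delta$ and $g_n\Delta$ exceed a large fixed constant. Otherwise
put $Y_n=S$ and call every curve central. In both cases $d_Z$ is bounded for
proper nonannular $Z\subset Y_n$. We omit the index $n$.

Suppose that $d_\gamma\to\infty$ for some central curves $\gamma$. By {\bf M.1}
this is automatic in the second case. Choose $\delta,\delta'$ crossing $\gamma$
and derive $\beta,\beta'$ by Lemma~\ref{surg}. Distance in the curve graph is
bounded in terms of the intersection number. Hence, if $\delta$ leaves $Y$, each
arc of $\delta\cap Y$ crosses $\gamma$ many times, and every wide class contains
an arc lying in $Y$. Thus $\beta,\beta'\subset Y$.

Let $\mu,\mu'$ be the markings of $Y$ formed by $\gamma$ and the projections of
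$\Delta$, respectively $g_n\Delta$, to $Y\setminus\gamma$ and to the annulus of
$\gamma$. All the distances $d_Z(\beta,\mu)$ are bounded. If $\gamma$ meets $Z$,
use $i(\beta,\gamma)\le2$. If $Z\subset Y\setminus\gamma$, use {\bf M.2} and the
fact that $\beta$ meets $Z$ in arcs of $\delta$. For the annulus of $\gamma$, use
part 2 of Lemma~\ref{surg}, which bounds the twisting of both $\beta$ and
$\delta$ relative to $\tau$. By {\bf M.3}, $i(\beta,\mu)$ is bounded, and so is
$i(\beta',\mu')$.

By {\bf M.1}, the pants decompositions of $\mu$ and $\mu'$ are joined by a path
of bounded length that keeps $\gamma$. Markings with the same pants decomposition
differ, up to a bounded change, by twists about its curves. Markings of $Y$
containing $\gamma$ have finitely many topological types. This gives the product
$T_\gamma^kh$. The factors of $h$ change the twisting about $\gamma$ by a bounded
amount, so $|k|\to\infty$. This is case {\bf A}.

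Suppose now that $d_\gamma$ is bounded for central $\gamma$. Choose
$\delta,\delta'$ meeting $Y$, and $\alpha\in\pi_Y(\delta)$,
$\alpha'\in\pi_Y(\delta')$ as in the statement. Along the Teichm\"uller geodesic
the systole moves from $\alpha$ to $\alpha'$ in the curve graph at a coarsely
bounded speed. For a time tending to infinity, it and all its neighbours are
therefore central. By {\bf M.2} and {\bf M.4} this segment is uniformly
thick.\qed

We record what thickness gives in case {\bf B}. The flat structure of unit area
at an integer time $j$ assigns to $\alpha,\alpha'$ lengths $w_j=e^jw_0$ and
$w_j'=e^{-j}w_0'$. By compactness of the thick part of the moduli space, there
are $h_j\in\D(Y)$, with $h_j^{-1}h_{j+1}$ in a fixed finite set, such that
\begin{equation}\label{thick}
\bigl(h_j^{-1}\alpha/w_j,\ h_j^{-1}\alpha'/w_j'\bigr)
\mbox{ stays in a compact set of filling pairs.}
\end{equation}
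We extend the $h_j$ to $S$. The lengths $w_j,w_j'$ are bounded below on the
segment, so both are large in its middle. The flat lengths of essential arcs of
$Y$ are also bounded below. Hence, for all laminations $x$ on $S$,
\begin{equation}\label{arcs}
i(x,\partial Y)\le C_1\bigl(i(x,\alpha)/w_j+i(x,\alpha')/w_j'\bigr).
\end{equation}

\section{Teichm\"uller space and laminations. Graph description.}

We recall the coordinates of \cite{CF,FG2}. A triangulation $\tau$, possibly with
self-folded triangles, is dual to a three-valent fat graph. The space $\RR^\tau$
of numbers $z_e$ on its edges has a constant Poisson bracket, to which each
corner of a triangle contributes $\pm1$. The Casimir functions are the sums of
the $z_e$ around the punctures. The flip of a diagonal $Z$ in a quadrilateral
with consecutive sides $A,B,C,D$ acts by
\begin{equation}\label{flip}
(A,B,C,D,Z)\mapsto(A+\phi(Z),\,B-\phi(-Z),\,C+\phi(Z),\,D-\phi(-Z),\,-Z).
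\end{equation}
Contributions of coinciding sides are added, and the sign of the bracket is fixed
by $\{A,Z\}=1$. For $\phi(z)=\log(1+e^z)$ these are shear coordinates on the
Teichm\"uller space. For $\phi(z)=\max(z,0)$ they are coordinates on the space of
measured laminations, whose leaves may spiral to the punctures. The subspace $V$
where the Casimir functions vanish describes metrics with cusps in the first case
and compactly supported laminations in the second.

The trace $\tr_\delta$ of the holonomy of a curve is a sum of at most
$2^{|\delta|_\tau}$ exponentials $e^{\lambda(z)}$ of linear forms of norm at most
$|\delta|_\tau$, and $i(x,\delta)=2\max_\lambda\lambda(x)$. Thus
$i(\cdot,\delta)$ and $2\log\tr_\delta$ are $C|\delta|_\tau$-Lipschitz and differ
by at most $C|\delta|_\tau$.

All our piecewise linear (PL) functions are continuous, homogeneous, and have
finitely many pieces. If $u,v\ge0$ are PL and $u$ vanishes wherever $v$ does,
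then $u\le Cv$, as one checks on the rays of a common simplicial fan. We denote
by $\nu_\gamma(x)$ the $\ell^1$-distance from $x$ to the set of laminations that
neither cross nor contain $\gamma$. In particular,
\begin{equation}\label{nu}
\nu_\gamma\le C\bigl(i(\cdot,\beta)+i(\cdot,\gamma)\bigr)
\quad\mbox{if $\beta$ crosses $\gamma$.}
\end{equation}

Let $\Gamma=\gamma_1\cup\dots\cup\gamma_r$. Its {\em cone} is
$\{\sum t_j\gamma_j:t_j>0\}$. On this cone each $z_e$ has the sign of
$z_e(\Gamma)$, since disjoint curves cannot cross a quadrilateral in transverse
directions. The multicurve cuts the edges of $\tau$ into segments. Their parallel
classes, which we call {\em strips}, are the edges of a triangulation
$\tau_\Gamma$ of the punctured surface $S\setminus\Gamma$. Define a linear map
${\sf r}:\RR^\tau\to\RR^{\tau_\Gamma}$ by assigning to a strip the sum of the
$z_e$ over its segments. Both new punctures at $\gamma_j$ get the Casimir function
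$\ell_j=\sum_ei(e,\gamma_j)z_e$. The forms $\pm\ell_j/2$ occur in
$\tr_{\gamma_j}$, so $|\ell_j|\le i(\cdot,\gamma_j)$.

\begin{lemma}\label{cut}
{\bf 1.} For $x$ near the cone of $\Gamma$, the vector ${\sf r}(x)$ describes the
restriction of the lamination $x$ to $S\setminus\Gamma$. The map ${\sf r}$ is
Poisson, and its kernel is spanned by the $\gamma_j$.

\noindent{\bf 2.} Let $\phi(z)-\phi(-z)=z$. If $Z(\Gamma)=0$, then ${\sf r}$
turns {\rm(\ref{flip})} into the same formula for a flip of $\tau_\Gamma$. If
$Z(\Gamma)<0$ or $Z(\Gamma)>0$, and $\phi(z)$ is replaced by $0$ or $z$
respectively, then the flip changes neither $\tau_\Gamma$ nor ${\sf r}(z)$.
\end{lemma}

\noindent{\bf Proof.} Represent $x$ by a measured foliation with one
three-pronged singularity in each triangle. Then $x_e$ is the signed transverse
distance between the singularities adjacent to $e$. For $x$ in the cone, the
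strips carry the saddle connections. For nearby $x$, the distances add up along a
strip to the distance between the singularities at its ends. This proves the
first assertion and identifies the kernel.

In the bracket of two strips, a maximal stretch where they run side by side
contributes $+1$ at one end and $-1$ at the other. Only the corners of
$\tau_\Gamma$ remain, so ${\sf r}$ is Poisson.

If $Z(\Gamma)=0$, then $\Gamma$ only cuts off corners of the quadrilateral, and
the middle segment of $Z$ is a whole strip, which is flipped. Otherwise
$\tau_\Gamma$ does not change. Part 1 now gives part 2 for $\phi(z)=\max(z,0)$.
For $Z(\Gamma)=0$, the linear part and the coefficient of $\phi(Z)$ must agree
separately, so the assertion holds for every $\phi$.\qed

\section{Quantization}

Put $\hbar=b^2$ and $Q=b+b^{-1}$. Faddeev's quantum dilogarithm
$$
e_b(z)=\exp\Bigl(\frac14\int_{\RR+i0}\frac{e^{-2izw}\,dw}{w\sinh(bw)\sinh(w/b)}\Bigr)
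$$
is holomorphic in $Q$ for ${\rm Re}\,Q>0$. For real $z$ it has modulus one
whenever $Q>0$. It tends to $1$ exponentially as $z\to-\infty$, it satisfies
$e_b(z)e_b(-z)={\rm const}\cdot e^{\pi iz^2}$, and it obeys the operator pentagon
identity \cite{FKV}. The function $\phi_b=(\log e_b)'/2\pi i$ is the function
$\phi^\hbar$ of \cite{CF} rescaled: $\phi_b(z)=\phi^\hbar(2\pi bz)/2\pi b$.

Fix real values $c$ of the Casimir functions. Let $H$ be the irreducible
representation of the relations $[z_e,z_f]=\{z_e,z_f\}/2\pi i$ with these values.
The quantum flip is (\ref{flip}) with $\phi=\phi_b$. It consists of a linear
substitution and conjugation by $e_b(Z)$.

The relations between flips are generated by the square, commutation and pentagon
relations \cite[Theorem~1]{CF}. By the identities just quoted, the product of
dilogarithms along a closed path of flips is therefore a constant times a
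metaplectic operator independent of $Q$. (We include translations among
metaplectic operators.) For $Q>0$ we obtain operators $z_e^\tau$ on $H$ for every
$\tau$, and a projective unitary representation $\rho=\rho_Q$ of $\D(S)$ which
permutes them. Each $\rho_Q(g)$ is a product of dilogarithms of linear forms and
a metaplectic operator. In particular it extends to a holomorphic family of
bounded invertible operators for ${\rm Re}\,Q>0$.

Our results are the following.

\begin{theorem}\label{mix}
For any $c$, any $\psi,\chi\in H$ and any compact interval $I\subset(0,\infty)$,
$$
\int_I|\langle\rho_Q(g)\chi,\psi\rangle|^2\,dQ\longrightarrow0
\qquad\mbox{as $g\to\infty$ in $\D(S)$.}
$$
\end{theorem}

\begin{theorem}\label{main}
Let $S$ have genus $g\ge1$ and at least one puncture. Every subgroup of its
mapping class group with amenable image in $Sp(2g,\ZZ)$ has the Haagerup
property. If $g=1$, so does the whole mapping class group.
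\end{theorem}

\begin{corollary}
The following groups have the Haagerup property.

\lab{C.1} The Torelli group of a surface of positive genus with at least one
puncture or boundary component.

\lab{C.2} The braid groups of a closed oriented surface of genus at least two.

\lab{C.3} The fundamental group of an oriented bundle with closed fibre of genus
at least two, if the monodromy has amenable image in $Sp(2g,\ZZ)$ and the
fundamental group of the base has the Haagerup property.
\end{corollary}

\noindent{\bf Remarks.}

{\bf 1.} Theorem~\ref{mix} concerns the whole group $\D(S)$. The action on
homology enters only in the construction of almost invariant vectors.

{\bf 2.} We do not claim decay of matrix coefficients for each individual $Q$.

\subsection{Properties of the length operators}

From now on, constants are uniform for $Q$ and $c$ in compact sets.

Subtracting a constant vector from $z^\tau$, we regard $H$ as the quantization of
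$V$. Let ${\sf g}_x$, $x\in V$, be the Gaussian coherent states of $\tau$, chosen
equivariantly. The map $J\psi(x)=\langle{\sf g}_x,\psi\rangle$ is an isometry
$H\to L^2(V)$. Put $\Op_\tau(u)=J^*uJ$. We omit $\tau$ when it is fixed.

An operator $U$ between two such spaces is {\em local along} a map $\pi$ if
$$
|\langle{\sf g}_y,U{\sf g}_x\rangle|\le C_N(1+|\pi(y)-x|)^{-N}\quad\mbox{for all }N.
$$
Here $\pi$ is Lipschitz, and preimages of unit balls have bounded volume.
Products of local operators are local, and local operators preserve the Schwartz
space. Metaplectic operators and changes of the Gaussian are local. The Schur
test gives
\begin{equation}\label{schur}
\|U\Op(u)-\Op(u\circ\pi)U\|\le C\Lip(u).
\end{equation}

A symmetric operator $A$ on the Schwartz space {\em has symbol} $u$ if
$\Lip(u)\le C$ and $\|A-\Op(u)\|\le C$. Since $[u,JJ^*]$ is bounded, $A$ is then
essentially self-adjoint and $\|JA-uJ\|\le C$. Duhamel's formula and the Fourier
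transform give
\begin{equation}\label{calc}
\|JF(A/t)-F(u/t)J\|\le C_F/t
\end{equation}
for smooth $F$ with compactly supported derivative. Thus products of operators
$F(A/t)$ can be computed on the symbols with an error $O(1/t)$. In particular
they commute up to this error, and a product is $O(1/t)$ if the product of the
corresponding functions vanishes. We fix a smooth decreasing function $f$ equal
to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

A bounded sequence $\xi_k\in H$ is {\em deep} along $\Gamma$ if the distributions
of $x/k$ under $|J\xi_k(x)|^2dx$ are tight and all their limits are carried by
the cone of $\Gamma$.

\begin{prop}
\lab{P.1} Flips, and hence the operators $\rho(g)$, are local along the
corresponding PL coordinate changes, also for complex $Q$. For real $b\le1$ they
are local along the coordinate changes of the Teichm\"uller space with shear
coordinates $2\pi bx$, with constants independent of $b$.

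\lab{P.2} Let $h$ preserve the components of $\Gamma$ and their sides. There is a
unitary operator $\rho^\Gamma(h)$ with $(\rho(h)-\rho^\Gamma(h))\xi_k\to0$ for all
deep sequences. It commutes with $\ell=(\ell_1,\dots,\ell_r)$, and for each value
of $\ell$ it is, up to a phase, the operator of $h$ for $S\setminus\Gamma$.
Moreover $\rho^\Gamma(T_{\gamma_j})={\rm const}\cdot e^{iP_j(\ell)}$ for real
quadratic polynomials $P_j$ independent of $Q$.

\lab{P.3} For each curve $\gamma$ there are a self-adjoint operator $L_\gamma$
and an isometry $W:H\to L^2(\RR,ds)\otimes H'$ with
$$
WL_\gamma=2|s|W,\qquad\rho(T_\gamma)={\rm const}\cdot e^{\pi iL_\gamma^2/2}.
$$
The isometry is local along a PL map $\pi(s,\theta,x')$, where $\theta$ is
conjugate to $s$. Translation in $\theta$ is twisting along $\gamma$, the shear
$\theta\mapsto\theta+2s$ is $T_\gamma$, and
$$
i(\pi,\gamma)=2|s|,\qquad|\partial_\theta\,i(\pi,\delta)|\le i(\gamma,\delta),
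\qquad\nu_\gamma\circ\pi\asymp|s|+|\theta|.
$$

\lab{P.4} We have $\rho(g)L_\gamma\rho(g)^{-1}=L_{g\gamma}$, and the operators of
disjoint curves commute. For any $\xi$ the sequence
$\rho(T_{\gamma_1}\cdots T_{\gamma_r})^k\xi$ is deep along $\Gamma$.

\lab{P.5} $\|L_\delta-\Op_\tau(i(\cdot,\delta))\|\le C|\delta|_\tau$ for all
$\delta$ and $\tau$.

\lab{P.6} Put $L_\Gamma=\sum L_{\gamma_j}$. If $\beta$ is derived from
$(\delta,\Gamma)$, then for $t\ge1$
$$
\|\one(L_\beta-CL_\Gamma>Ct)\,\one(L_\delta\le t)\|\le C/t.
$$

\lab{P.7} Fix $\psi$ and $R$. The joint spectral measures of
$\rho(T_{\gamma_1}),\dots,\rho(T_{\gamma_r})$ in the vectors
$\one(L_\Gamma\le R)\psi$ are absolutely continuous on the $r$-torus, uniformly
over all multicurves $\Gamma$ and all $Q\in I$.
\end{prop}

\noindent{\bf Proof of P.1.} Let $\Sigma$ be real, and let $a$ and $\Sigma''$ be
bounded with all derivatives. Integration by parts shows that multiplication by
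$a(z)e^{2\pi i\Sigma(z)}$ is local and shifts the momentum by $\Sigma'(z)$. The
function $e_b$ has this form with $\Sigma'-\max(z,0)$ bounded.

For real $b\le1$ take $a=1$ and $\Sigma'=\phi_b$. By the integral formula,
$\phi_b$ is the convolution of $(2\pi b)^{-1}\log(1+e^{2\pi bz})$ with a logistic
probability density of width $O(b)$. So the difference of these two functions and
all derivatives of $\phi_b$ are bounded independently of $b$.\qed

\noindent{\bf Proof of P.2.} Write $\rho(h)$ as a product of flips. Replace
$e_b(Z)$ by $1$ if $Z(\Gamma)<0$ and by its asymptotic form
${\rm const}\cdot e^{\pi iZ^2}$ if $Z(\Gamma)>0$. Flips preserve deep sequences,
and on such a sequence these $Z$ tend to $-\infty$ or $+\infty$ in probability.
The replacement is therefore asymptotically exact.

By Lemma~\ref{cut}, the operators ${\sf r}(z)$ satisfy the commutation relations
of $S\setminus\Gamma$, and their commutant is generated by the $\ell_j$. A
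replaced flip does not change them, and a retained one acts as a flip of
$\tau_\Gamma$. For $h=T_{\gamma_j}$ the resulting path in $S\setminus\Gamma$ is
closed, so $\rho^\Gamma(h)$ is a metaplectic operator in this commutant.\qed

\noindent{\bf Proof of P.3 and P.4.} Suppose first that some ideal arc crosses
$\gamma$ exactly once. Then $\gamma$ is the core of an annulus formed by two
triangles of a triangulation. Let $z_1,z_2$ belong to its interior edges, and put
$q=(z_1+z_2)/2$, $p=(z_1-z_2)/2$, so that $[p,q]=1/2\pi i$ and
$i(\cdot,\gamma)=2\max(|q|,p)$. Write $H=L^2(\RR,dq)\otimes H'$. The twist, with a
suitable choice of handedness, is a single flip:
$\rho(T_\gamma)={\rm const}\cdot e^{2\pi iq^2}e_b(p+q)$.

Kashaev's theorem \cite{K2} (see also \cite{TF}) applies for real $b$ and for
$|b|=1$. It states that the functions
$$
\frac{e_b(s+q+iQ/2-i0)}{e_b(s-q-iQ/2+i0)}\,e^{-2\pi iqs+\pi Qs}
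$$
are even in $s$ and are eigenfunctions of this operator with eigenvalues
${\rm const}\cdot e^{2\pi is^2}$. For $s>0$ they form a complete orthogonal
system with the measure $4\sinh(2\pi bs)\sinh(2\pi s/b)\,ds$. Taking the odd
square root of this density, we obtain a unitary map $W$ onto the odd functions
of $s$, with kernel
$$
m(s)\,\overline{k(s+q)}\,k(s-q)\,e^{-2\pi isq},\qquad
k(y)=e^{\pi Qy-\pi iy^2}e_b(y+iQ/2-i0).
$$
Here $m(0)=0$, and $m$ is bounded with all derivatives on $s\ge-1$. The function
$k$ has a single singularity ${\rm const}/(y-i0)$. Together with its derivatives
it decreases rapidly at $-\infty$ and is bounded at $+\infty$.

By oddness it suffices to study the kernel cut off to $s\ge-1$. Using
$2s=(s+q)+(s-q)$, write it as
$$
\Bigl(a_0+\frac{a_1}{s-q-i0}+\frac{a_2}{s+q+i0}\Bigr)e^{-2\pi isq}.
$$
The $a_j$ are bounded with all derivatives, $a_0$ decreases rapidly off the
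sector $|q|\le s$, and $a_1,a_2$ are supported near their singular lines. The
first term is a Fourier transform localized to this sector. After the factors
$e^{-\pi is^2}$ and $e^{-\pi iq^2}$ are removed, the second term is a
pseudodifferential operator whose symbol decreases rapidly at positive
frequencies. The third is its mirror image. Hence $W$ is local along the even map
given for $s\ge0$ by
$$
\pi(s,\theta)=(q,p)=\begin{cases}(-\theta,\,s),&|\theta|\le s,\\
(s,\,2s+\theta),&\theta\le-s,\\(-s,\,2s-\theta),&\theta\ge s.\end{cases}
$$

This formula gives $i(\pi,\gamma)=2|s|$. It also gives the assertion on
$\nu_\gamma$, because $\nu_\gamma$ vanishes exactly when $z_1=z_2=0$. Homogeneous
maps at a bounded distance coincide, so the operator identity shows that $\pi$
takes the shear to $T_\gamma$. Translation in $\theta$ and twisting both commute
with $T_\gamma$, and far along an orbit both add multiples of the coordinate
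vector of $\gamma$. Hence they agree, which gives the bound on $\partial_\theta$.

These properties imply $i(\pi,\beta)=|\theta|\,i(\gamma,\beta)+O(|s|+|x'|)$. For
$\beta$ crossing $\gamma$ and smooth compactly supported $F$ we get the weak limit
\begin{equation}\label{vel}
F(L_\gamma)=\lim_{k\to\infty}\rho(T_\gamma)^{-k}
\Op\Bigl(F\Bigl(\frac{i(\cdot,\beta)}{k\,i(\gamma,\beta)}\Bigr)\Bigr)\rho(T_\gamma)^k .
\end{equation}
By (\ref{schur}) the right-hand side does not depend on the triangulation. So
$L_\gamma$ is independent of all choices and is equivariant.

It remains to treat a separating $\gamma$ with no puncture on one side. Choose a
nonseparating curve $\eta$ on that side, and let $q,p,W_\eta,\pi_\eta$ now refer
to $\eta$, so that $\ell=2q$. The operator $\rho(T_\gamma)$ commutes with
$L_\eta$, so $W_\eta$ turns it into multiplication by an operator function
$M(|s|)$. The operator $\rho^\eta(T_\gamma)$ is multiplication by an operator
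function $N(q)$.

Let $\xi$ be supported in one of the half-lines $\pm q>0$. The sequence
$e^{-2\pi ikq}\xi$ is deep. As $k\to\infty$, only the poles of the kernel
contribute to its transform, which is asymptotic to the odd extension of
$e^{-2\pi ikq}\xi$ times a fixed scalar function of constant modulus. Thus
{\bf P.2} gives $N(q)=M(|q|)$. Identifying $s$ with $q$, we obtain
$$
W_\eta\,\rho(T_\gamma)=\rho^\eta(T_\gamma)\,W_\eta .
$$

In $S\setminus\eta$ the curve $\gamma$ is the core of an annulus as above. Let
$U$ be the product of flips leading to it, $W'$ the transform of this annulus,
and $L(q)$ the resulting length operator on $H'$. Two sequences of flips
realizing $T_\gamma$ differ by a closed path, so
$$
N(q)={\rm const}\cdot e^{i(\lambda q^2+\mu q)}e^{\pi iL(q)^2/2}.
$$
By (\ref{vel}), $L(q)$ is determined by $N(q)$. It is therefore even in $q$, and
$\mu=0$. Take a lamination near the ray of $\eta$ that crosses $\eta$ and misses
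$\gamma$. It is fixed by the PL maps of $N(q)$ and of $e^{\pi iL(q)^2/2}$, but is
moved by the shear of $e^{i\lambda q^2}$ unless $\lambda=0$.

Put $W=W'UW_\eta$, and let $L_\gamma$ be the restriction of $L(q)$ to odd
functions. The operator assertions of {\bf P.3} follow. By Lemma~\ref{cut},
$\pi_\eta(y)$ and ${\sf r}(y)$ describe the same lamination in $S\setminus\eta$.
So the formulas for $i(\pi,\gamma)$ and $\nu_\gamma\circ\pi$ are inherited from
$W'$. The arguments for twisting and for (\ref{vel}) apply unchanged.

Let $\gamma'$ be disjoint from $\gamma$. For even smooth compactly supported $G$,
the operator $G(L_{\gamma'})$ commutes with $\rho(T_\gamma)$ and is local along
the identity. Its commutator with the operator under the limit in (\ref{vel}) is
$O(1/k)$. Hence $L_\gamma$ and $L_{\gamma'}$ commute.

Finally, consider the sequence in {\bf P.4}. If $\beta$ does not cross $\Gamma$,
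the distribution of $L_\beta/k$ tends to the point mass at $0$. If $\beta_j$
crosses only $\gamma_j$, the distribution of $L_{\beta_j}/k$ tends to that of
$i(\beta_j,\gamma_j)L_{\gamma_j}$, which has no atom at $0$. For any fixed curve,
{\bf P.3} shows that $L_\beta$ has symbol $i(\cdot,\beta)$. Finitely many of
these functions control $|x|$ and define the cone, so the sequence is deep by
(\ref{calc}).\qed

\noindent{\bf Proof of P.5.} There are finitely many types of pairs with
$|\delta|_\tau\le C_0$, and for them the bound follows from {\bf P.3}. By
{\bf M.5} and summation of a geometric series, it suffices to prove
$$
\|\Op_\tau(i(\cdot,\delta))-\Op_{\tau'}(i(\cdot,\delta))\|\le C|\delta|_\tau
$$
for each move of {\bf M.5}. For a flip this is (\ref{schur}).

For a twist, let $E=e^{2\pi is^2}$ and let $\sigma$ be the shear. We claim that
\begin{equation}\label{aniso}
\|E^{-1}\Op(u)E-\Op(u\circ\sigma)\|\le C\|\partial_\theta u\|_\infty .
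\end{equation}
The two operators are the integrals of $u\circ\sigma$ against the translates of
the projections onto $E^{-1}{\sf g}_0$ and ${\sf g}_0$. The kernels of these
projections agree on the diagonal $s=s'$. Their difference is therefore $[s,X]$,
where $X$ has a Schwartz kernel. Commutation with $s$ generates translation in
$\theta$, so integration by parts moves it onto $u$. The integral of a bounded
function $v$ against the translates of $X$ has norm at most
$\|v\|_\infty\|X\|_1$. This proves (\ref{aniso}).

For $\tau'=T_\gamma^k\tau$, apply (\ref{schur}) to $W$ at both ends and
(\ref{aniso}) $|k|$ times in between. The total error is at most
$C(|\delta|_\tau+|\delta|_{\tau'}+|k|\,i(\gamma,\delta))$. The standard
inequality for intersection numbers of twisted curves gives
$|k|\,i(\gamma,\delta)\le C(|\delta|_\tau+|\delta|_{\tau'})$.\qed

\noindent{\bf Proof of P.6.} Use the triangulation of Lemma~\ref{surg}. By
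{\bf P.5}, the operators $L_\beta-CL_\Gamma$ and $L_\delta/N$ have symbols with
uniform constants. By (\ref{der}) the first symbol is at most a constant times
the second. Apply (\ref{calc}).\qed

\noindent{\bf Proof of P.7.} It suffices to show that
$\|\one_E(L_{\gamma_1},\dots,L_{\gamma_r})\psi\|$ is uniformly small for finite
unions of boxes $E\subset[0,R]^r$ of small measure. We use induction on $r$.

Choose $\delta\in\Delta$ crossing $\Gamma$, and $\gamma,\beta$ as in part 3 of
Lemma~\ref{surg}. The vectors $\one(L_\delta>t)\psi$ tend to zero uniformly as
$t\to\infty$. By {\bf P.6} and (\ref{calc}), $f(L_\Gamma/t)\psi$ is therefore
close to the spectral subspace $L_\beta\le Ct$ for large $t$. For
$F\subset[0,R]$ and large $t'$ we have
$$
\|\one_F(L_\gamma)\,\one(L_\beta\le Ct)\|\le C/t'+C(t'|F|)^{1/2}.
$$
Indeed, insert $f(L_\gamma/t')$ and apply $W$. By (\ref{nu}) and {\bf P.3} the
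resulting vector lies in $|\theta|\le Ct'$ up to $O(1/t')$. In the factor
$L^2(\RR)$, the operator $\one_F(2|s|)J^*\one(|\theta|\le Ct')$ has
Hilbert--Schmidt norm at most $C(t'|F|)^{1/2}$. The pairs $(\gamma,\beta)$ have
finitely many types, so the estimate is uniform.

The other $L_{\gamma_j}$ commute with both $L_\gamma$ and $L_\beta$. Decomposing
over their spectrum, we see that the union of the $\gamma$-slices of $E$ of
length at most $\epsilon$ contributes an amount tending to zero with $\epsilon$.
The remaining slices lie over a set of measure at most $|E|/\epsilon$ in
$[0,R]^{r-1}$, to which the induction hypothesis applies.\qed

\subsection{Proof of Theorem \ref{mix}}

Let $\psi,\chi$ be unit vectors and $g_n\to\infty$. By Proposition~\ref{dich} it
suffices to prove {\bf S.1} and {\bf S.3} below. Statement {\bf S.2} is the
analytic step on which {\bf S.3} rests.

\lab{S.1} In case {\bf A}, $\langle\rho_Q(g_n)\chi,\psi\rangle\to0$ for every
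$Q>0$.

\lab{S.2} On a punctured surface $Y$ with bounded Casimir values, suppose that
(\ref{thick}) holds for $|j|\le m$, with $h_0=1$. Put
$u_j=i(\cdot,h_j^{-1}\alpha)/w_0$, $v_j=i(\cdot,h_j^{-1}\alpha')/w_0'$, and
$$
A=\rho(h_{-m})\Op(u_{-m})\rho(h_{-m})^{-1},\qquad B=\rho(h_m)\Op(v_m)\rho(h_m)^{-1},
$$
$$
K=(1+A)^{-1}(1+B)^{-1}.
$$
Then for large $m$, the set of $Q\in I$ for which $\|K\xi-\xi\|\le e^{-m/2}$ for
some unit vector $\xi$ has measure at most $C/m$.

\lab{S.3} In case {\bf B}, $\langle\rho_Q(g_n)\chi,\psi\rangle\to0$ in measure on
$I$.
\medskip

\noindent{\bf Proof of S.1.} Let $\psi_n,\chi_n$ be the images of
$\psi,\rho(g_n)\chi$ under the mapping class in case {\bf A}. Call a sequence of
vectors {\em centred} if, for some $C$, the mass of their $J$-transforms outside
the set $\nu_\gamma\le C\,i(\cdot,\gamma)+t$ tends to zero as $t\to\infty$,
uniformly in $n$. By {\bf P.6} and (\ref{nu}), the sequences $\psi_n$ and
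$\rho(T_\gamma^{k_n}h_n)^{-1}\chi_n$ are centred.

A fixed mapping class preserving $\gamma$ preserves centred sequences by
{\bf P.1}. So do arbitrary powers of $T_{\gamma'}$ for a fixed $\gamma'$ disjoint
and distinct from $\gamma$. To see this, apply {\bf P.3} to $\gamma'$. Neither
$i(\pi,\gamma)$ nor the zero set of $\nu_\gamma\circ\pi$ depends on $\theta$. We
may therefore replace $\nu_\gamma\circ\pi$ by the comparable function
$\nu'=\nu_\gamma(\pi(s,0,x'))$. The operator $\Op(\nu'-C\,i(\pi,\gamma))$
commutes with $e^{2\pi is^2}$, so its spectral distribution is unchanged by the
twists. Thus $\rho(T_\gamma)^{-k_n}\chi_n$ is centred.

Now apply {\bf P.3} to $\gamma$. Up to an arbitrarily small error, both centred
sequences lie in $\Omega=\{|\theta|\le C|s|+t\}$. In the factor $L^2(\RR)$ the
kernel of $Je^{2\pi iks^2}J^*$ has modulus
$$
(1+k^2)^{-1/4}\exp\Bigl(-\frac\pi2(s-s')^2
-\frac\pi2\,\frac{(\theta'-\theta-k(s+s'))^2}{1+k^2}\Bigr).
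$$
For large $|k|$ this is at most $C|k|^{-1/2}e^{-s^2-s'^2}$ on
$\Omega\times\Omega$. Its Hilbert--Schmidt norm there tends to zero.\qed

\noindent{\bf Proof of S.2.} By (\ref{thick}), $\Lip(u_j)\le Ce^j$,
$\Lip(v_j)\le Ce^{-j}$, and $u_0+v_0\ge|x|/C$.

We first find one value $Q_0$ for which $\|K\|\le1/4$. For real $b\le1$ put
$$
\tilde u_j(x)=\frac{\log\tr_{h_j^{-1}\alpha}(2\pi bx)}{\pi b\,w_0},
$$
and define $\tilde v_j$ similarly. These functions satisfy the same Lipschitz
bounds, and $|\tilde u_{-m}-u_{-m}|\le Ce^{-m}/b$. Apply (\ref{schur}) to each
step $h_j^{-1}h_{j-1}$, using the second part of {\bf P.1}. We get
$\|A-\Op(\tilde u_0)\|\le C+Ce^{-m}/b$ with $C$ independent of $b$, and likewise
for $B$. The sum of the hyperbolic lengths of a filling pair is bounded below on
the Teichm\"uller space \cite{Ke}, uniformly on compact sets of pairs. Hence
$\tilde u_0+\tilde v_0\ge1/(Cb)$. Write
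\begin{equation}\label{fact}
K=\bigl[(1+A)^{-1}J^*(1+\tilde u_0)\bigr]\,
\frac1{(1+\tilde u_0)(1+\tilde v_0)}\,
\bigl[(1+\tilde v_0)J(1+B)^{-1}\bigr].
\end{equation}
For $e^{-m}\le b$ the two brackets are bounded, so $\|K\|\le Cb$. Fix a small
$b$ and let $Q_0=b+b^{-1}$.

Next take a thin complex neighbourhood of a real interval containing $I$ and
$Q_0$. The steps belong to a finite set and are unitary for real $Q$, so we may
assume $\|\rho_Q(h_j)^{\pm1}\|\le e^{|j|/4}$ there. The same telescoping sum, now
with the functions $u_j$, has terms of norm at most $Ce^{-|j|/2}$. Thus
$A-\Op(u_0)$ and $B-\Op(v_0)$ are holomorphic and bounded independently of $m$.
For real $Q$ we have $A,B\ge0$. By the Cauchy estimate, $(1+A)^{-1}$ and
$(1+B)^{-1}$ are holomorphic and bounded in a thinner neighbourhood, again
independent of $m$.

Use (\ref{fact}) with $u_0,v_0$, and split the middle factor into its parts
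outside and inside a large fixed ball. This gives holomorphic operators with
$K=K_0+K_1$, $\|K_0\|\le1/4$ and $\|K_1\|_1\le C$. The function
$$
d(Q)=\det\bigl(1-(1-K_0)^{-1}K_1\bigr)=\det\bigl((1-K_0)^{-1}(1-K)\bigr)
$$
is holomorphic, with $|d|\le C$ and $|d(Q_0)|\ge1/C$. By the Riesz representation
of the subharmonic function $\log|d|$, we have $\int_I|\log|d||\,dQ\le C$. On the
set in question $|d|\le Ce^{-m/2}$, and Chebyshev's inequality finishes the
proof.\qed

\noindent{\bf Proof of S.3.} Fix $a>0$ and consider the values $Q\in I$ with
$|\langle\rho(g_n)\chi,\psi\rangle|\ge2a$. We show that for every large $m$ their
measure is at most $C/m$ once $n$ is large. Constants may depend on $a$, but not
on $m$ or $n$. Put $\Gamma=\partial Y$, which may be empty.

{\em Bounding the boundary lengths.} Let $E=\one(L_\alpha\le CL_\Gamma+t)$ and
$E'=\one(L_{\alpha'}\le CL_\Gamma+t)$. By {\bf P.6}, for a large fixed $t$ these
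projections change $\psi$ and $\rho(g_n)\chi$, respectively, by less than $a/4$.
For $j$ in the middle of the thick segment consider
$$
X=L_\Gamma-2C_1L_\alpha/w_j,\qquad X'=L_\Gamma-2C_1L_{\alpha'}/w_j'.
$$
In the triangulation $h_j\tau$ they have symbols whose sum is nonpositive, by
(\ref{arcs}). For large $n$ we have $X\ge R/2$ on the range of
$E\,\one(L_\Gamma>R)$, and similarly for $X'$. By (\ref{calc}),
$\|E'\,\one(L_\Gamma>R)E\|\le C/R$. Fix a large $R$, and put $R_1=CR+t$ and
$\psi'=\one(L_\Gamma\le R)E\psi$. Then
$$
\one(L_\alpha\le R_1)\psi'=\psi',\qquad\|\one(L_{\alpha'}\le R_1)\psi'\|\ge a.
$$

{\em Producing an almost fixed vector.} Take $\lceil4e^{2m}\rceil$ times $j$ in
the middle of the segment, spaced by $4m$. For large $n$ all the flat lengths
used below exceed $R_1$. Put $\zeta=f(L_{\alpha'}/w_j')\psi'$, so that
$\|\zeta\|\ge a$.

By (\ref{calc}) in the triangulation $h_{j+m}\tau$, the operators
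$f(L_\alpha/w_{j+2m})$ and $f(L_{\alpha'}/w_j')$ commute up to $Ce^{-m}$. So
$\zeta$ is within $Ce^{-m}$ of the subspace $L_\alpha\le2w_{j+2m}$. The spectral
masses of $\psi'$ in the intervals $w'_{j+4m}<L_{\alpha'}\le2w_j'$ add up to at
most $2$. For at least half of our times $j$, the vector $\zeta$ is therefore
also within $e^{-m}$ of the subspace $L_{\alpha'}\le w'_{j+4m}$.

Fix such a $j$. Take $j+3m$ as the origin of time, and apply a mapping class so
that $Y$ is one of finitely many fixed subsurfaces and $h_0=1$. Then
\begin{equation}\label{fixed}
\|(1+L_\alpha/w_0)^{-1}(1+L_{\alpha'}/w_0')^{-1}\zeta-\zeta\|\le Ce^{-m}.
\end{equation}

{\em Cutting out $Y$.} The deep sequence
$\xi_k=\rho(T_{\gamma_1}\cdots T_{\gamma_r})^k\zeta$ also satisfies
(\ref{fixed}). By {\bf P.5}, we may replace $(1+L_\alpha/w_0)^{-1}$ by
$$
\rho(h_{-m})\Op\bigl((1+u_{-m})^{-1}\bigr)\rho(h_{-m})^{-1}
$$
with an error $Ce^{-m}$, and similarly for the second factor. As $k\to\infty$,
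{\bf P.2} and Lemma~\ref{cut} allow us to replace $\rho$ by $\rho^\Gamma$, and
the intersection functions by those of $Y$ composed with ${\sf r}$.

The resulting operator commutes with $\ell$. For bounded $\ell$ it is within
$Ce^{-m}$ of $K(Q,\ell)\otimes1$, where $K(Q,\ell)$ is the operator of {\bf S.2}
with the values $\ell_j$ at the new punctures of $Y$. Indeed, changing the
Gaussian to one adapted to this splitting, or shifting the origin by a bounded
amount, costs only the Lipschitz constants of $u_{-m}$ and $v_m$.

Since $|\ell_j|\le i(\cdot,\gamma_j)$, estimate (\ref{calc}) gives $R_2$,
independent of $m$, with $\|\one(|\ell|>R_2)\xi_k\|\le a/4$. Let ${\cal B}_Q$ be
the compact set of $\ell$ with $|\ell|\le R_2$ for which $K(Q,\ell)$ moves some
unit vector by at most $e^{-m/2}$. By {\bf S.2} and Fubini's theorem,
\begin{equation}\label{bad}
\int_I|{\cal B}_Q|\,dQ\le C/m.
\end{equation}
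(If $r=0$, the single point of $\RR^0$ has measure one.)

By (\ref{fixed}), for large $k$ the part of $\xi_k$ with $|\ell|\le R_2$ and
$\ell\notin{\cal B}_Q$ has norm at most $Ce^{-m/2}$. Hence
$\|\one_{{\cal B}_Q}(\ell)\xi_k\|\ge a/2$. Let $P$ be the map of $\RR^r$ to the
torus given by the functions $\rho^\Gamma(T_{\gamma_j})$. By {\bf P.2}, the
distribution of $P(\ell)$ in $\xi_k$ converges to the joint spectral measure of
the twists in $\zeta$. This measure therefore gives the compact set
$P({\cal B}_Q)$ mass at least $a^2/4$. It is dominated by the measure in
{\bf P.7}, so $|P({\cal B}_Q)|\ge1/C$. The map $P$ is Lipschitz on bounded sets,
and thus $|{\cal B}_Q|\ge1/C$.

By (\ref{bad}), each time $j$ can serve only a set of values $Q$ of measure at
most $C/m$. Each of our values $Q$ is served by at least half of the times.
Averaging over $j$ proves {\bf S.3} and Theorem~\ref{mix}.\qed

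\subsection{Proof of Theorem \ref{main} and its corollaries}

The Haagerup property passes to subgroups, to finite products, and from a normal
subgroup with amenable quotient to the whole group \cite[Sec.~6.1]{CCJJV}. A
subgroup with amenable image in $Sp(2g,\ZZ)$ acts on $H_1(S,\ZZ)$ through an
amenable group. So it suffices to consider the group $G$ acting trivially on
$H_1(S,\ZZ)$ and, in genus one, the group $G$ acting trivially on $H_1(S,\ZZ/2)$
and on the punctures.

The torus $(\CC^*)^\tau$ parametrizes the framed $PGL_2(\CC)$-local systems whose
framings differ at the two ends of every edge. Flips act by the exponential of
(\ref{flip}) with $\phi(z)=\log(1+e^z)$ \cite{FG1}. These birational maps preserve
the Haar measures on the cosets of the subtorus $\exp(V\otimes\CC)$. We need two
more statements.

\lab{S.4} There is a $G$-invariant coset ${\cal X}$ such that $L^2({\cal X})$ has
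almost invariant vectors for $G$. On this coset $\log|x|\in V$.

\lab{S.5} For a suitable $c$ the following holds. For every finite subset of $G$
there are $Q>0$ and a finite rank operator $\Xi$ with $\|\Xi\|_2=1$ such that
$\|\rho_Q(g)\Xi\rho_Q(g)^{-1}-\Xi\|_2$ is as small as we wish on this subset.
\medskip

They imply the theorem. For a short interval $I$ around this $Q$, the function
$$
g\mapsto\frac1{|I|}\int_I\tr\bigl(\Xi^*\rho_Q(g)\,\Xi\,\rho_Q(g)^{-1}\bigr)\,dQ
$$
is positive definite, because the projective factors cancel. It is close to $1$
on the given subset, and it tends to zero at infinity by Theorem~\ref{mix}.
\medskip

\noindent{\bf Proof of S.4.} Let $\bar S$ be the closed surface and $\Pi$ the set
of punctures. In the first case let ${\cal A}\subset PGL_2(\CC)$ be the group of
translations and $\omega\in H^1(\bar S,\Pi;{\cal A})$ a generic class. In the
second let ${\cal A}$ be the Klein four-group and $\omega$ a class mapping
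$\pi_1(\bar S)$ onto ${\cal A}$. By Poincar\'e duality, $G$ fixes $\omega$.

Choose a generic point $y_p\in\CC P^1$ for each puncture, and a base lift of one
puncture to the universal cover. To the lift of $p$ reached by a path $l$ assign
the point $\omega(l)y_p$. This is a framed local system $x^0$ fixed by $G$.

Triangulate the $4g$-gon with opposite sides identified by diagonals from one
vertex, and insert the other punctures by subdividing triangles. Then $\omega$ is
nontrivial on every edge that is a loop. So $x^0$ lies in the torus of this
triangulation, and $G$ acts biholomorphically near $x^0$. The monodromy around
the punctures is trivial, hence $\log|x^0|\in V$. Let ${\cal X}$ be the coset of
$x^0$.

A tangent vector at $x^0$ determines a class in $H^1(S,{\mathfrak{sl}}_2)$ with
twisted coefficients. The vectors with zero class are variations of the points
$y_p$, and $G$ fixes them. In the first case ${\mathfrak{sl}}_2$ has a filtration
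with trivial quotients. This gives a filtration of the cohomology by subquotients
of $H^1(S,\CC)$, on which $G$ acts trivially. In the second case
${\mathfrak{sl}}_2$ is a sum of three nontrivial characters, so its cohomology on
the closed torus vanishes. Then $H^1(S,{\mathfrak{sl}}_2)$ embeds in
$\bigoplus_p{\mathfrak{sl}}_2$, on which $G$ acts through a finite group.

In both cases the derivatives at $x^0$ form an amenable group preserving the
Lebesgue measure on the tangent space of ${\cal X}$. Average a compactly
supported probability density over a F\o lner set and take the square root. This
function is almost invariant under the given derivatives. Shrinking it towards
$x^0$, we obtain almost invariant functions on ${\cal X}$.\qed

\noindent{\bf Proof of S.5.} Let $b=\epsilon+i\sqrt{1-\epsilon^2}$, so that
$Q=2\epsilon\to0$. Introduce the normal operators
$$
\hat x_e=\pm e^{2\pi iz_e}e^{2\pi\epsilon z_e},
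$$
with the plus sign only for inner edges of self-folded triangles. The unitaries
$e^{2\pi iz_e}$ commute, and $[\epsilon z_e,z_f]=O(\epsilon)$. Functions of the
$\hat x_e$ therefore define a homomorphism $\Theta_\tau$ from
$C_0((\CC^*)^\tau)$ to the algebra of bounded families of operators modulo those
tending to zero in norm.

Monomials that are trivial on $\exp(V\otimes\CC)$ become scalars, so
$\Theta_\tau$ factors through one coset, on which $\log|x|\in V$. Adding real
constants to the $z_e$ changes $c$ and multiplies the $\hat x_e$ by arbitrary
phases. We choose $c$ so that this coset is ${\cal X}$.

We next show that flips become classical. For real $z$, the product formula
\cite{FKV} expresses $e_b(z)$ as the ratio of
$$
\prod_{k\ge0}\bigl(1+e^{\pi ib^2(2k+1)}e^{2\pi bz}\bigr)
$$
to its complex conjugate, and $-e^{\pi ib^2}=e^{-2\pi\epsilon+O(\epsilon^2)}$. Let
$x=-e^{2\pi(i+\epsilon)z}$ stay in a compact subset of
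$\CC\setminus(-\infty,0]$. For $n\in\ZZ$ and bounded real $t$, the shift
$z\mapsto z+n+t\epsilon$ multiplies $e^{2\pi bz}$ by
$e^{2\pi\epsilon(n+it)+O(\epsilon^2)}$. The change in the logarithm of the
product is a Riemann sum tending to $\frac12(n+it)\log(1+x)$. Thus, uniformly,
\begin{equation}\label{ratio}
\frac{e_b(z+n+t\epsilon)}{e_b(z)}=\Bigl(\frac{1+x}{|1+x|}\Bigr)^n|1+x|^{it}+o(1).
\end{equation}

Suppose an edge $e$ occurs $n_1$ times among the sides $A,C$ of (\ref{flip}) and
$n_2$ times among $B,D$. Then $z_e'=e_b(Z)^{-1}(z_e+n_2Z)e_b(Z)$. Apply
(\ref{ratio}) to $e^{2\pi iz'_e}$ and $e^{2\pi it\epsilon z_e'}$. After a cutoff
in $\hat x_Z$, the phase and the imaginary powers of the modulus of $\hat x_e'$
tend to those of
$$
\hat x_e\,\hat x_Z^{\,n_2}(1+\hat x_Z)^{n_1-n_2}.
$$
The Weyl relations produce an extra sign $(-1)^{n_1n_2}$. It is negative exactly
when $e$ becomes or ceases to be the inner edge of a self-folded triangle, so our
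choice of signs absorbs it. By Fourier expansion, $\Theta_\tau$ and
$\Theta_{\tau'}$ are related by the classical flip on functions compactly
supported off the set $x_Z<0$. Hence
\begin{equation}\label{eg}
\rho(g)\Theta(F)\rho(g)^{-1}=\Theta(F\circ g^{-1})
\end{equation}
for $g$ in our finite set and $F$ compactly supported in a certain open subset of
${\cal X}$ of full measure.

Put $d=\dim V$. For compactly supported $F$, the class $\Theta(F)$ is unchanged
by compression to the spectral subspace $\sum z_e^2\le C/\epsilon^2$. It
therefore has representatives $\Xi_\epsilon$ of rank $O(\epsilon^{-d})$. The
limit of $\epsilon^d\tr\Xi_\epsilon$ along an ultrafilter does not depend on the
choice of such a representative, and it defines a Radon measure on ${\cal X}$.
This measure is nonzero, because
$\tr\Op(F(\epsilon\,\cdot))=\epsilon^{-d}\int F$ for functions $F$ on $V$.

Conjugation by a translation $v\in V$ multiplies $\hat x$ by
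$e^{2\pi(i+\epsilon)v}$, and every element of $\exp(V\otimes\CC)$ is a limit of
such factors. So our measure is a Haar measure. Together with (\ref{eg}) this
gives
$$
\frac{\|\rho(g)\Xi_\epsilon\rho(g)^{-1}-\Xi_\epsilon\|_2}{\|\Xi_\epsilon\|_2}
\longrightarrow\frac{\|F\circ g^{-1}-F\|_{L^2({\cal X})}}{\|F\|_{L^2({\cal X})}}.
$$
The admissible functions $F$ are dense in $L^2({\cal X})$, so {\bf S.4} completes
the proof of {\bf S.5} and of Theorem~\ref{main}.\qed

For {\bf C.1}, glue a twice punctured disc to each boundary component. This
embeds the mapping class group in that of a punctured surface and does not change
the action on $H_1(\bar S)$. For {\bf C.2}, the Birman exact sequence embeds the
braid group in the mapping class group of the punctured surface, with trivial
image in $Sp(2g,\ZZ)$. For {\bf C.3}, the group embeds in the product of the
fundamental group of the base and ${\rm Aut}^+(\pi_1\bar S)$. The latter is the
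mapping class group of the once punctured fibre, and Theorem~\ref{main} applies
to the image in it.\qed

\begin{thebibliography}{99}
\bibitem{BKMM} J.~Behrstock, B.~Kleiner, Y.~Minsky, L.~Mosher, {\it Geometry and
rigidity of mapping class groups}, Geom. Topol. 16 (2012).
\bibitem{Bell} M.~C.~Bell, {\it Simplifying triangulations}, arXiv:1604.04314.
\bibitem{CF} L.~Chekhov, V.~V.~Fock, {\it Quantum Teichm\"uller space},
arXiv:math/9908165.
\bibitem{CCJJV} P.-A.~Cherix, M.~Cowling, P.~Jolissaint, P.~Julg, A.~Valette,
{\it Groups with the Haagerup property}, Birkh\"auser, 2001.
\bibitem{CR} Y.-E.~Choi, K.~Rafi, {\it Comparison between Teichm\"uller and
Lipschitz metrics}, J. London Math. Soc. 76 (2007).
\bibitem{CM} F.~Costantino, B.~Martelli, {\it An analytic family of
representations for the mapping class group of punctured surfaces},
arXiv:1210.2666.
\bibitem{Di} T.~Dimofte, {\it Complex Chern--Simons theory at level $k$ via the
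3d-3d correspondence}, Comm. Math. Phys. 339 (2015).
\bibitem{FKV} L.~D.~Faddeev, R.~M.~Kashaev, A.~Yu.~Volkov, {\it Strongly coupled
quantum discrete Liouville theory. I}, Comm. Math. Phys. 219 (2001).
\bibitem{FG1} V.~V.~Fock, A.~B.~Goncharov, {\it Moduli spaces of local systems
and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).
\bibitem{FG2} V.~V.~Fock, A.~B.~Goncharov, {\it Dual Teichm\"uller and lamination
spaces}, Handbook of Teichm\"uller theory I, 2007.
\bibitem{GJV} M.~P.~Gomez Aparicio, P.~Julg, A.~Valette, {\it The Baum--Connes
conjecture: an extended survey}, arXiv:1905.10081.
\bibitem{Ha} U.~Hamenst\"adt, {\it Geometry of the mapping class groups I:
boundary amenability}, Invent. Math. 175 (2009).
\bibitem{Jo} D.~Johnson, {\it An abelian quotient of the mapping class group
${\cal I}_g$}, Math. Ann. 249 (1980).
\bibitem{K1} R.~M.~Kashaev, {\it Quantization of Teichm\"uller spaces and the
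quantum dilogarithm}, Lett. Math. Phys. 43 (1998).
\bibitem{K2} R.~M.~Kashaev, {\it On the spectrum of Dehn twists in quantum
Teichm\"uller theory}, arXiv:math/0008148, Theorem~1; proof in {\it The quantum
dilogarithm and Dehn twists in quantum Teichm\"uller theory}, Integrable
structures of exactly solvable two-dimensional models of quantum field theory,
Kluwer, 2001.
\bibitem{Ke} S.~Kerckhoff, {\it Lines of minima in Teichm\"uller space}, Duke
Math. J. 65 (1992).
\bibitem{Ki} Y.~Kida, {\it The mapping class group from the viewpoint of measure
equivalence theory}, Mem. Amer. Math. Soc. 196 (2008).
\bibitem{MM} H.~Masur, Y.~Minsky, {\it Geometry of the complex of curves II},
Geom. Funct. Anal. 10 (2000).
\bibitem{Me} G.~Mess, {\it The Torelli groups for genus 2 and 3 surfaces},
Topology 31 (1992).
\bibitem{Qu} H.~Queffelec, {\it Khovanov--Seidel braid representation},
arXiv:2405.14298.
\bibitem{Ra} K.~Rafi, {\it A characterization of short curves of a Teichm\"uller
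geodesic}, Geom. Topol. 9 (2005).
\bibitem{SS} G.~Schrader, A.~Shapiro, {\it The algebraic modular functor
conjecture in type $A_n$ quantum Teichm\"uller theory}, arXiv:2509.03820.
\bibitem{TF} L.~A.~Takhtajan, L.~D.~Faddeev, {\it The spectral theory of a
functional-difference operator in conformal field theory}, Izv. Math. 79 (2015).
\bibitem{Te} J.~Teschner, {\it An analog of a modular functor from quantized
Teichm\"uller theory}, arXiv:math/0510174.
\bibitem{Th} L.~E.~Thomas, {\it Time dependent approach to scattering from
impurities in a crystal}, Comm. Math. Phys. 33 (1973).
\end{thebibliography}
\end{document}
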